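\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bA}{\mathbf A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fG}{\mathfrak G}
\newcomm{\fg}{\mathfrak g}
\newcommand{\eps}{\epsilon}
\newcommand{\rd}{\partial}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Flux}{Flux}

\begin{document}

\title{Global regularity and concentration of charge for non-abelian Chern--Simons--Dirac equations}
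\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Chern--Simons--Dirac equations on $\R^{1+2}$ with an arbitrary compact gauge group and arbitrary mass. Smooth data of any finite charge give rise to a solution which is smooth outside the future light cones of finitely many points, and a definite amount of charge concentrates at each of these points. In particular, small charge alone implies global regularity. In the massless case it also implies decay at the linear rate for compactly supported spinors. The proof controls the holonomy of the connection along all causal curves.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Chern--Simons--Dirac equations on $\R^{1+2}$ with a general compact gauge group. Chae and Oh \cite{CO} constructed global decaying solutions for compactly supported spinors that are small in a covariant $H^5$ norm, and singled out the large data problem as a major open question. The only known coercive conserved quantity is the charge, and it is invariant under scaling.

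Our main result (Theorem~\ref{thm:main}) describes the maximal smooth solution for data of arbitrary size. Regularity can be lost only through concentration of a fixed amount of charge at a point, and hence only at finitely many points. Global regularity for small charge follows (Theorem~\ref{thm:global}), as does decay in the massless case (Theorem~\ref{thm:decay}).

The equations are recalled in Section~\ref{subsec:eq} and the theorems are stated in Section~\ref{subsec:thm}. Sections~\ref{subsec:ideas}--\ref{subsec:outline} present the ideas, the earlier work and the plan of the paper.

\subsection{Non-abelian Chern--Simons--Dirac equations}\label{subsec:eq}
Let $\fG$ be a compact Lie group. Fix an invariant inner product on its Lie algebra $\fg$, an orthonormal basis $\{T_a\}$ of $\fg$, and a finite dimensional unitary representation $W$ of $\fG$. The unknowns are a $\fg$-valued 1-form $A$ and a function $\psi$ with values in $\C^2\otimes W$. Put $x^0=t$, $\bD_\mu=\rd_\mu+A_\mu$, $F=dA+A\wedge A$, and
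\[
\alpha^0=I,\qquad \alpha^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\alpha^2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\beta=\begin{pmatrix}0&-i\\i&0\end{pmatrix}.
\]
For $m\in\R$ and $\kappa\neq0$, the equations read
\begin{equation}\label{CSD}\tag{CSD}
\alpha^\mu\bD_\mu\psi=im\beta\psi,\qquad F=\kappa^{-1}\star J,\qquad
J^\mu=-i\sum_a\langle\alpha^\mu T_a\psi,\psi\rangle T_a .
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is linear in its first slot, and
\[
\star J=J^0\,dx^1\wedge dx^2+J^1\,dx^2\wedge dt+J^2\,dt\wedge dx^1 .
\]
This is the system of \cite[Section~1.2]{CO}, written in a spinor basis in which the matrices $\alpha^\mu=\gamma^0\gamma^\mu$ are real.

An \emph{initial data set} is a pair $(a,\psi_0)$ on $\{t=0\}$ satisfying
\[
\rd_1a_2-\rd_2a_1+[a_1,a_2]=\kappa^{-1}J^0(\psi_0).
\]
Its \emph{charge} is $Q=\int|\psi_0|^2dx$. The scaling $(A,\psi)\mapsto\lambda(A,\psi)(\lambda t,\lambda x)$ replaces $m$ by $\lambda m$ and leaves $Q$ unchanged.

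\subsection{Main theorems}\label{subsec:thm}
Let $\cC^+(X)$ and $\cC^-(X)$ be the closed solid future and past light cones of a point $X$.

\begin{theorem}\label{thm:main}
There exists $\eps_0>0$, depending only on $\fG$, its inner product and $W$, with the following property. Let $m\in\R$ and $\kappa\ne0$, and let $(a,\psi_0)$ be any smooth initial data set of finite charge $Q$. Then there are $n\ge0$ pairwise spacelike separated points $X_k=(t_k,x_k)$, with $t_k>0$, such that:
\begin{enumerate}
\item The initial value problem for \eqref{CSD} has a smooth solution on
\[
\cO=\{t\ge0\}\setminus\bigcup_{k=1}^n\cC^+(X_k),
\]
which is unique up to a smooth gauge transformation.
\item Charge concentrates at each $X_k$:
\[
q(X_k):=\lim_{t\uparrow t_k}\int_{|x-x_k|\le t_k-t}|\psi(t,x)|^2\,dx\ \ge\ \eps_0|\kappa|,
\qquad\sum_{k=1}^nq(X_k)\le Q .
\]
In particular, $n\le Q/(\eps_0|\kappa|)$.
\end{enumerate}
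\end{theorem}

The reflection $(t,x)\mapsto(-t,-x)$ only changes the sign of $m$, so the same holds towards the past. We obtain the next statement at once.

\begin{theorem}\label{thm:global}
For every $m\in\R$, every smooth initial data set with $Q<\eps_0|\kappa|$ has a smooth solution on all of $\R^{1+2}$.
\end{theorem}

When $m=0$, these solutions decay like free waves.

\begin{theorem}\label{thm:decay}
In Theorem~\ref{thm:global}, suppose that $m=0$ and that $\psi_0$ is compactly supported. Then for each $k\ge0$ there is a constant $C_k$, depending on the data, such that
\[
|\bD^{(k)}\psi(t,x)|\le C_k\,(1+|t|+|x|)^{-\frac12}\,\bigl(1+\bigl||t|-|x|\bigr|\bigr)^{-\frac32-k}.
\]
\end{theorem}

\begin{remark}
In \cite{CO}, five covariant derivatives of $\psi_0$ must be small, to a degree that depends on the size of the support. Theorem~\ref{thm:global} places no restriction on derivatives or on the support.
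\end{remark}

\begin{remark}
Charge does play a role in the dynamics: the abelian equations have non-decaying vortices \cite{CKP}, the simplest of charge $4\pi|\kappa|$. We do not determine the optimal $\eps_0$, and we do not study which data have $n\geq1$. For $m\neq0$ we prove no decay.
\end{remark}

\subsection{Main ideas}\label{subsec:ideas}
In this discussion $|\kappa|=1$, and we work in a causal diamond through which a small charge $\eps$ flows.

\subsubsection*{The problem of the gauge}
Conservation of charge bounds $F$ in $L^1$ on each time slice. This is the endpoint excluded from Uhlenbeck's construction of Coulomb gauges in two dimensions \cite{Uh}. The potential is expected to lie only in weak $L^2$, and this does not make the term $[A_1,A_2]$ locally integrable. We therefore use no elliptic gauge.

\subsubsection*{Holonomy along causal curves}
Our basic quantity is the largest difference $w$ between the parallel transports along two causal curves that run from the past vertex of the diamond to the same point. It is gauge invariant. When $w$ is small, we find a gauge and a time function $g$ of oscillation about $w$ such that
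\begin{equation}\label{eq:dom}
|A(v)|\le dg(v)\quad\text{for every causal vector }v .
\end{equation}
At each point, the gauge comes from the Steiner point of the set of all transports, and $g$ from the mean width of this set. Under \eqref{eq:dom}, the charge identity alone shows that $\psi$ is close to a free wave.

\subsubsection*{The flux of a free wave}
We prove that the flux of the current of a free wave through a loop formed by two causal curves is bounded by a constant times the charge. This is not a consequence of the conservation law, since a causal curve can wind arbitrarily often around the flow lines of a general conserved causal current. We write the flux as a symplectic area and extend the curve to a half-plane. The area then splits into a Dirichlet integral and a term controlled by a Carleson measure estimate.

\subsubsection*{The problem of non-commutativity}
For a non-abelian group, holonomy is not a flux, and \eqref{eq:dom} gives no bound on the integral of $|A\wedge A|$ over a surface. We bisect the curve repeatedly according to the values of $g$, and span the resulting loops by pieces of light cones. On a light cone, $|F|$ is controlled by the charge. The error in the $k$th generation turns out to be $O(2^{-k/2}(w^2+w\eps))$. This gives $w\le C(w^2+\eps)$, and so $w\le C\eps$.

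\subsubsection*{From holonomy to regularity}
Once \eqref{eq:dom} holds, the preceding argument does not need the connection to be unitary. We apply it a second time, to a triangular connection which encodes the linearized equations. This bounds $\bD\psi$ in $L^2$ modulo an infinitesimal gauge transformation. Hence $\rd|\psi|$ is bounded in $L^2$, and this subcritical bound implies smoothness.

\subsection{History of the problem and related results}\label{subsec:history}
Most of the literature treats the abelian equations locally in time. After Huh \cite{Huh}, local well-posedness in $H^s$, $s>\frac14$, was proved by Huh--Oh \cite{HO}, Okamoto \cite{Ok} and Bournaveas--Candy--Machihara \cite{BCM2}; see also Pecher \cite{Pe}. Cho--Hong \cite{CH} reached $B^{1/4}_{2,1}$, and the preprint \cite{Pre} announces the range $s>0$. These results are subcritical and cannot be iterated using the charge. The recent paper of Lee--Yang \cite{LY} lists the global problem in the Coulomb gauge as open. In one space dimension, global well-posedness is known \cite{BCM1}. For general gauge groups, the closest earlier work is \cite{CO}.

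Theorem~\ref{thm:global} is a counterpart of the critical small data theorems for wave maps \cite{Tao}, Maxwell--Klein--Gordon \cite{KST}, Yang--Mills \cite{KT}, and Maxwell--Dirac in dimensions $d\ge4$ \cite{GO}. Those proofs rest on frequency-localized renormalization, which we do not use. The form of Theorem~\ref{thm:main} recalls Struwe's theorem on the harmonic map heat flow \cite{St}.

Several of our devices come from elsewhere. Functions that increase along a cone of directions are built by optimizing over curves in \cite{ACP,FS}. The bound on the motion of the Steiner point by the change in mean width is used in \cite{BKLLS}. The summation over bisections is the sewing argument of \cite{Yo,Gu,FdP}. The extension of a curve to a half-plane is modelled on \cite{BA}; see \cite{NS} for the symplectic area on $\dot H^{1/2}$. Theorem~\ref{thm:decay} is deduced by the conformal method, as in \cite{Ch}.

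\subsection{Structure of the paper}\label{subsec:outline}
\begin{itemize}
\item Section~\ref{sec:setup} introduces diamonds and the associated flux norm.
\item Section~\ref{sec:red} reduces the theorems to one a priori estimate, Proposition~\ref{prop:main}.
\item Section~\ref{sec:free} contains the estimates for free waves.
\item Section~\ref{sec:hol} constructs the gauge and proves the holonomy estimate.
\item Section~\ref{sec:proof} proves Proposition~\ref{prop:main}.
\item Appendix~\ref{app} treats the temporal gauge and the conformal inversion.
\end{itemize}

\section{Geometric setup and notation}\label{sec:setup}

\subsection{Conventions}
Multiplying $\psi$ by a constant, we assume $|\kappa|=1$. We add to $W$ a faithful representation, in which $\psi$ has zero component. Thus we may regard $\fG$ as a closed subgroup of $U(W)$. A function on a compact set is called smooth if it is smooth in a neighborhood of the set.

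A \emph{free wave} is a smooth solution of $\alpha^\mu\rd_\mu\phi=0$ on $\R^{1+2}$. For a matrix-valued 1-form $\bA$ and a Lipschitz curve $\gamma$, the \emph{transport} $P_\gamma$ is the final value of the solution of $\dot P+\bA(\dot\gamma)P=0$ with initial value $I$.

\subsection{Diamonds, chords and lunes}
We identify the point $(t,x)$ with the real symmetric matrix
\[
X=tI-x^1\alpha^1-x^2\alpha^2,
\]
whose eigenvalues are $t\pm|x|$. A vector is \emph{causal} if its matrix is positive semidefinite, and \emph{timelike} if it is positive definite. Both notions thus include being future directed. A \emph{causal curve} is a Lipschitz curve with causal velocity. Unless stated otherwise, it is parametrized by $t$.

If $Y-X$ is timelike, the \emph{diamond} $\cD(X,Y)=\cC^+(X)\cap\cC^-(Y)$ is compact and convex, and it contains every causal curve from $X$ to $Y$. If $Y-X$ is null, the segment is the only such curve. The lower boundary $\rd_-\cD$ of a diamond meets the upper boundary along an ellipse, the \emph{rim}. The flat spacelike region bounded by the rim is the \emph{waist}.

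A \emph{chord} of $\cD(X,Y)$ is a path made of two null segments, from $X$ to a point of the rim and then to $Y$. The chords through an arc of the rim sweep out a part of $\rd\cD$, which we call a \emph{lune}. The difference of any two chords is the boundary of a lune.

\begin{lemma}\label{lem:lunes}
Let $c_1,c_2,c$ be chords of $\cD(X,Y)$, $\cD(Y,Z)$ and $\cD(X,Z)$. Then the cycle $c_1+c_2-c$ is the boundary of a sum of at most four oriented lunes of diamonds contained in $\cD(X,Z)$.
\end{lemma}

\begin{proof}
Take a plane through $X,Y,Z$. It is timelike, so it has null coordinates in which $X=(0,0)$, $Y=(p_1,q_1)$, $Z=(p_2,q_2)$, with $0<p_1<p_2$ and $0<q_1<q_2$. Three lunes move the corners of $c_1,c_2,c$ to $(p_1,0)$, $(p_2,q_1)$, $(p_2,0)$. The cycle then becomes the boundary of $[p_1,p_2]\times[0,q_1]$. This is a difference of two chords of the diamond with vertices $(p_1,0)$ and $(p_2,q_1)$.
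\end{proof}

\subsection{The flux norm}
For smooth $\Psi$ with values in $\C^2\otimes\C^N$, the vector $j^\mu(\Psi)=\langle\alpha^\mu\Psi,\Psi\rangle$ is causal. Let $S$ be a part of a graph $t=f(x)$, where $f$ is 1-Lipschitz. Then
\[
\Flux_S(\Psi)=\int_S\star j(\Psi)=\int\bigl\langle(I-\rd_1f\,\alpha^1-\rd_2f\,\alpha^2)\Psi,\Psi\bigr\rangle\,dx,
\]
and the matrix in the integrand is positive semidefinite. For a diamond $\cD$, define
\[
\|\Psi\|_\cD^2=\sup_{S\subset\cD}\Flux_S(\Psi).
\]
This seminorm increases with $\cD$.

The diamond lies between two 1-Lipschitz graphs. Truncating any other graph by these two produces one that spans the rim. The divergence theorem therefore gives
\begin{equation}\label{eq:energy}
\|\Psi\|_\cD^2\le\Flux_{S_0}(\Psi)+\int_\cD|\rd_\mu j^\mu(\Psi)|,
\end{equation}
where $S_0$ is either the waist or $\rd_-\cD$. The last term vanishes for free waves and for solutions of \eqref{CSD}.

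A \emph{time function} on $\cD$ is a smooth $g$ with $dg(v)>0$ for all causal $v\ne0$. By compactness, $dg(v)\ge cv^0$ for some $c>0$. Since $\cD$ is convex, no two points of a level set are causally related, so each level set lies in a 1-Lipschitz graph. By the coarea formula,
\begin{equation}\label{eq:coarea}
\int_\cD dg(j(\Psi))\le(\osc_\cD g)\,\|\Psi\|_\cD^2 .
\end{equation}

Let $\Psi_1,\dots,\Psi_N$ be the $\C^2$-valued components of $\Psi$. A \emph{flux form} $\cF(\Psi,\Psi')$ is a matrix of 2-forms, each of whose entries is a fixed linear combination of the forms $\star\langle\alpha\Psi_k,\Psi'_l\rangle$. We write $\cF(\Psi)=\cF(\Psi,\Psi)$. An example is $\kappa^{-1}\star J$. The Cauchy--Schwarz inequality on the two halves of $\rd\cD$ gives
\begin{equation}\label{eq:cone}
\int_{\rd\cD}|\cF(\Psi,\Psi')|\le C\|\Psi\|_\cD\|\Psi'\|_\cD ,
\end{equation}
where the form is pulled back to $\rd\cD$ before the absolute value is taken.

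\section{Reduction to the main a priori estimate}\label{sec:red}

\subsection{The main a priori estimate}
For $t<0$ let $B_t=\{t\}\times\{|x|\le|t|\}$.

\begin{proposition}[Main a priori estimate]\label{prop:main}
There is $\eps_0>0$ such that the following holds. Let $\cD$ be the diamond with vertices $(-2r,0)$ and $(0,0)$, and let $(A,\psi)$ be a smooth solution of \eqref{CSD} in a neighborhood of $\cD\setminus\{0\}$. If
\[
\|\psi\|_{L^2(B_{-r})}^2+|m|r\le\eps_0,
\]
then
\begin{equation}\label{eq:main}
\sup_{-r\le t<0}\bigl\|\rd_{t,x}|\psi|\bigr\|_{L^2(B_t)}<\infty .
\end{equation}
\end{proposition}

In the rest of this section we deduce the theorems from Proposition~\ref{prop:main}.

\begin{lemma}\label{lem:higher}
If \eqref{eq:main} holds, then every $\bD^{(k)}\psi$ is bounded on $\cD\setminus\{0\}$.
\end{lemma}

\begin{proof}
In this proof constants may depend on the solution and on $r$.

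Let $f$ be locally Lipschitz, with $\|\rd_{t,x}f\|_{L^2(B_{t'})}\le E$ for $-r\le t'\le t$. Its mean $\bar f(t)$ on $B_t$ is the mean of $f(t,|t|y)$ over $|y|\le1$. Hence $|\bar f'(t')|\le CE/|t'|$ for these $t'$, and $|\bar f(t)-\bar f(-r)|\le CE\log(r/|t|)$. The Poincar\'e--Sobolev inequality gives $\|f-\bar f\|_{L^6(B_t)}\le C|t|^{1/3}E$. Since $|B_t|^{1/6}=C|t|^{1/3}$, we obtain
\begin{equation}\label{eq:L6}
\|f\|_{L^6(B_t)}\le C\bigl(E+|\bar f(-r)|\bigr).
\end{equation}
In particular, $\|\psi\|_{L^6(B_t)}\le C$.

Let $E_k(t)=\sup_{-r\le t'\le t}\|\bD^{(k)}\psi\|_{L^2(B_{t'})}$. The commutator of two covariant derivatives is $F$, and $J$ is an equivariant quadratic expression in $\psi$. Therefore
\[
|(\alpha^\mu\bD_\mu-im\beta)\bD^{(k)}\psi|\le C\sum_{k_1+k_2+k_3=k-1}|\bD^{(k_1)}\psi|\,|\bD^{(k_2)}\psi|\,|\bD^{(k_3)}\psi| .
\]
The charge inequality in the backward cone now gives
\[
E_k(t)\le C+C\int_{-r}^t\sum_{k_1+k_2+k_3=k-1}\ \prod_{i=1}^3\|\bD^{(k_i)}\psi\|_{L^6(B_{t'})}\,dt' .
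\]
Thus $E_1$ is bounded. By \eqref{eq:L6} and the diamagnetic inequality, $\|\bD^{(l)}\psi\|_{L^6(B_t)}\le C(1+E_{l+1}(t))$. For $k\ge2$, at most one $k_i$ equals $k-1$. Induction and Gronwall's inequality then bound every $E_k$. Consequently each $|\bD^{(k)}\psi|$ lies in $W^{1,6}$ of the three dimensional cone $\bigcup_tB_t$, and is bounded there. The rest of $\cD$ is contained in a compact set where the solution is smooth.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\cO$ be the maximal domain of the smooth solution in the temporal gauge (Appendix~\ref{app:temporal}). Its complement $\mathcal K$ in $\{t\ge0\}$ is closed, lies in $\{t>0\}$, and contains the future cone of each of its points.

Call $X\in\mathcal K$ \emph{minimal} if $\cC^-(X)\cap\mathcal K=\{X\}$. For $Y\in\mathcal K$, any point of least time in the compact set $\cC^-(Y)\cap\mathcal K$ is minimal. So $\mathcal K$ is the union of the future cones of its minimal points. Distinct minimal points are spacelike separated.

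Let $X$ be minimal. The charge in the time slices of $\cC^-(X)$ is nonincreasing, so the limit $q(X)$ exists. Suppose $q(X)<\eps_0$. After a translation, Proposition~\ref{prop:main} applies to a small diamond with future vertex $X$. Lemmas~\ref{lem:higher} and \ref{lem:cont} then give $X\in\cO$, a contradiction. Hence $q(X)\ge\eps_0$.

Given finitely many minimal points $X_k=(t_k,x_k)$, consider the graph of
\[
f(x)=\max\Bigl\{0,\ \max_k\min\{t_k-\delta,\ t_k-|x-x_k|\}\Bigr\}.
\]
It lies in $\cO$, and the flux through it is $Q$. For small $\delta>0$ it contains the disjoint discs $\{t=t_k-\delta,\ |x-x_k|\le\delta\}$. Thus $\sum_kq(X_k)\le Q$, and there are only finitely many minimal points. \qed

\subsection{Proof of Theorem~\ref{thm:decay}}
It suffices to treat the future. By scaling and translation, place the data at $t=3$, with $\psi_0$ supported in $|x|\le1$. For $t\ge3$, the spinor is then supported in $\{t-|x|\ge2\}$.

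Lemma~\ref{lem:inv} produces a solution $(\tilde A,\tilde\psi)$ in $\{|\tilde x|<-\tilde t\}$. The slice $\tilde t=-\frac13$ corresponds to a hyperboloid in $\{t\ge3\}$. On this slice, $\tilde\psi$ has charge $Q$ and is supported in $|\tilde x|\le\frac16$.

In the radial gauge on the disc $|\tilde x|<\frac13$, the connection has only an angular component. This component is independent of the radius for $|\tilde x|>\frac16$, where the curvature vanishes. So the data extend to a smooth initial data set on $\R^2$ of the same charge. By Theorem~\ref{thm:global} and uniqueness in backward cones, all covariant derivatives of $\tilde\psi$ are bounded on $\{|\tilde x|<-\tilde t\le\frac13\}$.

The rest of $\{t\ge3,\ t-|x|\ge2\}$ has compact closure. Finally, $\psi(X)=\tau^{-1}X^{-1}\tilde\psi(-X^{-1})$ with $\tau^2=t^2-|x|^2$, and
\[
|X^{-1}|=(t-|x|)^{-1},\qquad\rd(X^{-1})=-X^{-1}(\rd X)X^{-1},\qquad\rd\log\tau=\tfrac12\tr(X^{-1}\rd X).
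\]
The stated bounds follow from the chain rule. \qed

\section{Estimates for free waves}\label{sec:free}

The constants in this section are absolute. The goal is the following result.

\begin{proposition}\label{prop:free}
Let $\phi$ be a $\C^2$-valued free wave and $\cD$ a diamond.
\begin{enumerate}
\item If the diamonds $\cD_i=\cD(Y_{i-1},Y_i)$, $1\le i\le n$, are contained in $\cD$, then
\begin{equation}\label{eq:chain}
\sum_i\|\phi\|_{\cD_i}^2\le C\|\phi\|_\cD^2 .
\end{equation}
\item If $\gamma,\gamma'$ are causal curves joining the vertices of $\cD$, and $S$ is a Lipschitz 2-chain with $\rd S=\gamma-\gamma'$, then
\begin{equation}\label{eq:loop}
\Bigl|\int_S\star j(\phi)\Bigr|\le C\|\phi\|_\cD^2 .
\end{equation}
\end{enumerate}
\end{proposition}

The form $\star j(\phi)$ is closed, so the choice of $S$ is irrelevant, and we may take $S\subset\cD$.

\subsection{Plane wave decomposition}
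By \eqref{eq:energy}, $\|\phi\|_\cD^2$ is the flux through the waist. Cut off the restriction of $\phi$ to the plane of the waist just outside the rim, and solve the free equation with these data. This does not change $\phi$ in $\cD$, and it makes the total charge $\|\phi(0)\|_{L^2}^2$ as close to $\|\phi\|^2_\cD$ as we like. So it suffices to prove Proposition~\ref{prop:free} with the total charge on the right-hand sides.

The matrices $\alpha^\mu$ are real and symmetric, so we may treat the real and imaginary parts of $\phi$ separately. By density in $H^k$, we may then assume that $\phi$ is real and that
\[
\phi(0,x)=\int e^{ix\cdot\xi}\hat\phi(\xi)\,d\xi,\qquad\hat\phi\in C_c^\infty(\R^2\setminus\{0\}).
\]

Put
\[
e_\theta=(\cos\theta,\sin\theta),\qquad\omega_\theta=(\cos2\theta,\sin2\theta),\qquad u_\theta(X)=e_\theta\cdot Xe_\theta=t-x\cdot\omega_\theta .
\]
Then $e_\theta e_\theta^T=\frac12(I+\omega_\theta\cdot\alpha)$, so any function of $u_\theta$ times $e_\theta$ solves the free equation. Define
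\[
\hat h_\theta(k)=2i\sgn(k)\,e_\theta\cdot\hat\phi(k\omega_\theta),\qquad h_\theta(u)=\int_\R e^{-iku}\hat h_\theta(k)\,dk .
\]
The functions $h_\theta$ are real and Schwartz, they depend smoothly on $\theta$, and $h_{\theta+\pi}=-h_\theta$. On $\R\times[0,\pi)$, the map $(k,\theta)\mapsto k\omega_\theta$ has Jacobian $2|k|$. It covers each $\xi\neq0$ twice, and the two corresponding vectors $e_\theta$ are orthonormal. Hence
\begin{equation}\label{eq:pw}
\phi(X)=\int_0^\pi h_\theta'(u_\theta(X))\,e_\theta\,d\theta,\qquad
\|\phi(0)\|_{L^2}^2=2\pi^2\int_0^\pi\!\!\int_\R|k|\,|\hat h_\theta(k)|^2\,dk\,d\theta .
\end{equation}
Conversely, by density, \eqref{eq:pw} defines an $L^2$ solution for any family $h_\theta$ for which the last integral is finite.

\begin{proof}[Proof of \eqref{eq:chain}]
For an interval $I$, let
\[
[h]_I^2=\iint_{I\times I}\frac{|h(u)-h(u')|^2}{|u-u'|^2}\,du\,du' .
\]
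Then $[h]_\R^2$ is a constant multiple of $\int|k||\hat h|^2$. Given $h|_I$, subtract its mean, reflect across the endpoints, and cut off at the scale of $I$. This standard extension gives a function $h^I$ with $(h^I)'=h'$ on $I$ and $[h^I]_\R\le C[h]_I$.

On $\cD_i$, the function $u_\theta$ takes its values in $I_{i,\theta}=[u_\theta(Y_{i-1}),u_\theta(Y_i)]$. Replacing $h_\theta$ in \eqref{eq:pw} by its extension from $I_{i,\theta}$ therefore does not change $\phi$ in $\cD_i$. The flux through the waist is at most the total charge, so
\[
\|\phi\|_{\cD_i}^2\le C\int_0^\pi[h_\theta]_{I_{i,\theta}}^2\,d\theta .
\]
For fixed $\theta$ the intervals do not overlap, so $\sum_i[h_\theta]^2_{I_{i,\theta}}\le[h_\theta]_\R^2$.
\end{proof}

\subsection{The flux as a symplectic area}
For smooth real functions $f_1,f_2$ with $f_i(\theta+\pi)=-f_i(\theta)$, let
\[
\Omega(f_1,f_2)=\mathrm{p.v.}\int_0^\pi\!\!\int_0^\pi\frac{f_1(\theta)f_2(\theta')}{2\sin(\theta'-\theta)}\,d\theta'\,d\theta .
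\]
For odd $n$, the inner integral multiplies $e^{in\theta}$ by $\frac{i\pi}2\sgn n$. So $\Omega$ is antisymmetric, and
\begin{equation}\label{eq:Omega}
|\Omega(f_1,f_2)|\le\tfrac\pi2\|f_1\|_{L^2(0,\pi)}\|f_2\|_{L^2(0,\pi)} .
\end{equation}
The vector $e_\theta\cdot\alpha^\mu e_{\theta'}$ equals $(\cos(\theta-\theta'),\cos(\theta+\theta'),\sin(\theta+\theta'))$. A direct computation then gives
\[
du_\theta\wedge du_{\theta'}=2\sin(\theta'-\theta)\star(e_\theta\cdot\alpha e_{\theta'}).
\]
Let $\mathbf h(X)$ be the function $\theta\mapsto h_\theta(u_\theta(X))$. By \eqref{eq:pw} and the last identity, the smooth 1-form
\[
\cB=\Omega(\mathbf h,d\mathbf h)\qquad\text{satisfies}\qquad d\cB=\star j(\phi).
\]
For bounded $x$, it decays rapidly as $|t|\to\infty$.

Prolong $\gamma$ and $\gamma'$ to all times by the same two rays parallel to the $t$-axis. By Stokes' theorem, \eqref{eq:loop} follows from the next lemma.

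\begin{lemma}\label{lem:line}
Let $X(t)=(t,x(t))$, $t\in\R$, be a causal curve with $\dot x$ compactly supported. Then $|\int_\R\cB(\dot X)\,dt|\le C\|\phi(0)\|_{L^2}^2$.
\end{lemma}

By mollifying $x(t)$ and multiplying it by $1-\delta$, we may assume that the curve is smooth and that $\sup|\dot x|<1$. Then each $u_\theta(t):=u_\theta(X(t))$ is an increasing bi-Lipschitz map of $\R$. For $a<b$ we set
\[
\Delta=X(b)-X(a),\qquad U=u_\theta(b)-u_\theta(a)=e_\theta\cdot\Delta e_\theta,\qquad\mathsf p=\frac{\sqrt{\det\Delta}}{U},
\]
\[
\mu(a,b)=\tr(\Delta^{-1}\dot X(a))\,\tr(\Delta^{-1}\dot X(b)).
\]

Tile the half-plane $\{p<q\}$ by the usual \emph{Whitney squares} $\cQ=I_1\times I_2$. Here $I_1,I_2$ are dyadic intervals of the same length $\ell$ which are not adjacent, but whose parents are. On $\cQ$ we have $\ell\le q-p\le4\ell$. The geometry of the curve enters through the following lemma.

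\begin{lemma}\label{lem:weight}
There is a continuous function $\Lambda(a,b,\theta)\ge2$ such that
\begin{align}
\int_0^\pi\Lambda^{1/4}\,\mathsf p\,d\theta&\le C\quad\text{for all }a<b,\label{eq:w1}\\
\iint_{(u_\theta(a),u_\theta(b))\in\cQ}\Lambda^{-1/4}\mu\,da\,db&\le C\quad\text{for all }\theta\text{ and }\cQ.\label{eq:w2}
\end{align}
\end{lemma}

\begin{proof}
Define $a^*<a$ and $b^*>b$ by $u_\theta(a^*)=u_\theta(a)-U$ and $u_\theta(b^*)=u_\theta(b)+U$. Put
\[
\Lambda=\tr\bigl(\Delta^{-1}(X(b^*)-X(a^*))\bigr).
\]

\emph{Proof of \eqref{eq:w1}.} Let $\tilde e=\Delta^{1/2}e_\theta/|\Delta^{1/2}e_\theta|$. Its argument $\tilde\theta$ satisfies $d\tilde\theta=\mathsf p\,d\theta$, and it ranges over an interval of length $\pi$.

Let $L\ge1$ and suppose $\Lambda>2+2L$. Then $\tr(\Delta^{-1}(X(b^*)-X(b)))>L$, or the corresponding inequality holds on $[a^*,a]$. The two cases are symmetric, and we treat the first.

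Let $b_L>b$ be the unique time for which $M=X(b_L)-X(b)$ has $\tr(\Delta^{-1}M)=L$. It does not depend on $\theta$. Since $b_L<b^*$, we have $e_\theta\cdot Me_\theta\le U$, that is,
\[
\tilde e\cdot\Delta^{-1/2}M\Delta^{-1/2}\tilde e\le1 .
\]
This positive matrix has a unit eigenvector $z$ with eigenvalue at least $L/2$, so $(\tilde e\cdot z)^2\le2/L$. Hence $\{\Lambda>2+2L\}$ has $d\tilde\theta$-measure at most $CL^{-1/2}$, and \eqref{eq:w1} follows.

\emph{Proof of \eqref{eq:w2}.} Write $u=u_\theta$, $e=e_\theta$, $[a_1,a_0]=u^{-1}(I_1)$ and $[b_0,b_1]=u^{-1}(I_2)$. Let $\Delta_i=X(b_i)-X(a_i)$. On the region of integration $U\ge\ell$, and so
\[
\Delta_0\le\Delta\le\Delta_1\le X(b^*)-X(a^*).
\]
Choose $z\ne0$ with $e\cdot\Delta_0z=0$. The function $v(t)=z\cdot X(t)z$ is increasing. Put $V=v(b)-v(a)$ and $V_1=v(b_1)-v(a_1)$. By the Cauchy--Schwarz inequality for $\Delta-\Delta_0\geq0$,
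\[
(e\cdot\Delta z)^2=(e\cdot(\Delta-\Delta_0)z)^2\le(U-\ell)V\le\tfrac34UV .
\]
So in the basis $(e,z)$, the quadratic form $\Delta$ is comparable to $\mathrm{diag}(U,V)$. For $M\ge0$, the number $\tr(\Delta^{-1}M)$ can be computed in any basis. It is therefore comparable to $e\cdot Me/U+z\cdot Mz/V$. This gives
\[
\Lambda\ge c\,\frac{V_1}V,\qquad
\mu\le C\Bigl(\frac{\dot u(a)}\ell+\frac{\dot v(a)}V\Bigr)\Bigl(\frac{\dot u(b)}\ell+\frac{\dot v(b)}V\Bigr).
\]
Consider the set where $2^{-k-1}V_1<V\le2^{-k}V_1$, with $k\geq 0$. There, both $v(a_0)-v(a)$ and $v(b)-v(b_0)$ lie in $[0,2^{-k}V_1]$. So the integral of $\mu$ over this set is at most $C$, while $\Lambda\ge c2^k$ on it. Summing over $k$ proves \eqref{eq:w2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
\emph{Step 1: extension to a half-plane.} Fix a real even $\varsigma\in C_c^\infty(\R)$ with $\varsigma(0)=1$. For $p\le q$ put
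\[
\tilde h_\theta(p,q)=\int e^{-ikp}\,\varsigma(k(q-p))\,\hat h_\theta(k)\,dk .
\]
Plancherel's theorem in $p$, at fixed $q-p$, gives
\begin{equation}\label{eq:dir}
\sum_{l=1}^3\int_0^\pi\!\!\iint_{p<q}(q-p)^{2l-2}|\nabla^l\tilde h_\theta|^2\,dp\,dq\,d\theta\le C\|\phi(0)\|_{L^2}^2 .
\end{equation}
By Sobolev's inequality on each Whitney square, it follows that
\begin{equation}\label{eq:samp}
\int_0^\pi\sum_\cQ\sup_\cQ\,(q-p)^2|\nabla\tilde h_\theta|^2\,d\theta\le C\|\phi(0)\|_{L^2}^2 .
\end{equation}

For $a\le b$, let $H(a,b)$ be the function $\theta\mapsto\tilde h_\theta(u_\theta(a),u_\theta(b))$. It is smooth, vanishes for large $b-a$, and decays rapidly in $a$. Moreover, $H(t,t)=\mathbf h(X(t))$. Stokes' theorem for the form $\Omega(H,dH)$ gives
\begin{equation}\label{eq:stokes}
\Bigl|\int\cB(\dot X)\,dt\Bigr|\le2\iint_{a<b}\bigl|\Omega\bigl(\dot u(a)f_1,\ \dot u(b)f_2\bigr)\bigr|\,da\,db,
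\end{equation}
where $(f_1,f_2)=(\nabla\tilde h_\theta)(u_\theta(a),u_\theta(b))$ and $\dot u(t)=e_\theta\cdot\dot X(t)e_\theta$.

\emph{Step 2: an algebraic identity.} Write $e=e_\theta$ and $e'=e_{\theta'}$. For $y,z\in\R^2$,
\[
(y\cdot e)(z\cdot e')=(z\cdot e)(y\cdot e')+\det(y,z)\sin(\theta'-\theta).
\]
Multiply by $(y\cdot e)(z\cdot e')$ and insert the result in the definition of $\Omega$. With $Z_i=\int_0^\pi f_ie\,d\theta$, we get
\[
\Omega\bigl((y\cdot e)^2f_1,(z\cdot e)^2f_2\bigr)
=\Omega\bigl((y\cdot e)(z\cdot e)f_1,(y\cdot e)(z\cdot e)f_2\bigr)+\tfrac12\det(y,z)(y\cdot Z_1)(z\cdot Z_2).
\]
Now write the positive matrices $\dot X(a)$ and $\dot X(b)$ as sums of matrices $yy^T$ and $zz^T$. By \eqref{eq:Omega},
\begin{equation}\label{eq:split}
|\Omega(\dot u(a)f_1,\dot u(b)f_2)|\le\frac\pi4\int_0^\pi\dot u(a)\dot u(b)\,|f|^2d\theta+\frac12\bigl|\det\bigl(\dot X(a)Z_1,\dot X(b)Z_2\bigr)\bigr|,
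\end{equation}
where $|f|^2=f_1^2+f_2^2$. After the change of variables $(p,q)=(u_\theta(a),u_\theta(b))$, the integral of the first term over $a<b$ is bounded by \eqref{eq:dir}.

\emph{Step 3: the remainder.} We have
\[
|\Delta^{-1/2}\dot X Z_i|\le\tr(\Delta^{-1}\dot X)\,|\Delta^{1/2}Z_i|,\qquad|\Delta^{1/2}Z_i|\le\int_0^\pi|f|\,U^{1/2}d\theta .
\]
Applying $\Delta^{-1/2}$ to both vectors divides their determinant by $\sqrt{\det\Delta}$. Using Cauchy--Schwarz and \eqref{eq:w1}, we find
\[
\bigl|\det(\dot X(a)Z_1,\dot X(b)Z_2)\bigr|\le\mu\Bigl(\int_0^\pi U|f|\,\mathsf p^{1/2}d\theta\Bigr)^2\le C\mu\int_0^\pi U^2|f|^2\Lambda^{-1/4}d\theta .
\]
Integrate over $a<b$, and for each $\theta$ split the integral according to Whitney squares. By \eqref{eq:w2} and \eqref{eq:samp}, the result is at most $C\|\phi(0)\|_{L^2}^2$. Together with \eqref{eq:stokes} and \eqref{eq:split}, this proves the lemma, and hence Proposition~\ref{prop:free}.
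\end{proof}

\section{Gauge construction and the holonomy estimate}\label{sec:hol}

\subsection{A gauge adapted to causal curves}
We state the construction in a form that covers both the connection and its linearization.

Let $\cD$ be a diamond with past vertex $O$. Let $E$ be a Euclidean space of dimension $d_E$, and let $\xi_0\in E$. Let $\mathsf A$ and $B$ be smooth 1-forms on $\cD$, where $\mathsf A$ takes values in the skew endomorphisms of $E$ and $B$ takes values in $E$. For a causal curve $\gamma$ starting at $O$, let $\xi_\gamma$ be the final value of the solution of
\begin{equation}\label{eq:ode}
\dot\xi+\mathsf A(\dot\gamma)\xi=B(\dot\gamma)
\end{equation}
with initial value $\xi_0$. Define the \emph{reachable set}
\[
R(X)=\{\xi_\gamma:\ \gamma\text{ is a causal curve from }O\text{ to }X\}.
\]

\begin{lemma}\label{lem:gauge}
The set $R(X)$ is compact and depends continuously on $X\in\cD$ in the Hausdorff metric. For every $\delta>0$ there are a smooth $\chi:\cD\to E$ and a time function $g$ such that
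\begin{align}
|d\chi(v)+\mathsf A(v)\chi-B(v)|&\le dg(v)\qquad\text{for causal }v,\label{eq:g1}\\
\osc_\cD g&\le d_E\sup\nolimits_{X\in\cD}\diam R(X)+\delta,\label{eq:g2}\\
|\chi(X)-\xi|&\le d_E\diam R(X)+\delta\qquad\text{for }\xi\in R(X).\label{eq:g3}
\end{align}
\end{lemma}

\begin{proof}
The solution of \eqref{eq:ode} is continuous under uniform convergence of equi-Lipschitz curves. By the Arzel\`a--Ascoli theorem, $R$ is compact-valued and upper semicontinuous. On $\rd_-\cD$ it is a single point, so it is continuous there.

Elsewhere, take $O=0$, so that $X$ is timelike. Given a causal curve $\gamma:[0,1]\to\cD$ from $0$ to $X$, consider
\[
\rho\mapsto(1-\eta)\gamma(\rho)+\rho\,(X'-(1-\eta)X).
\]
This curve ends at $X'$, and it is causal when $|X'-X|$ is small compared with $\eta$. This proves lower semicontinuity.

For a nonempty compact $R\subset E$, let $H_R(n)=\max_{\xi\in R}\xi\cdot n$. With $dn$ the invariant probability measure on the unit sphere, set
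\[
\mathsf s(R)=d_E\int H_R(n)\,n\,dn,\qquad\mathsf w(R)=d_E\int H_R(n)\,dn .
\]
These are the Steiner point and a multiple of the mean width. Under rigid motions of $E$, the first is equivariant and the second is invariant. If $R\subset R'$, then $H_R\le H_{R'}$, and so
\begin{equation}\label{eq:steiner}
|\mathsf s(R')-\mathsf s(R)|\le\mathsf w(R')-\mathsf w(R).
\end{equation}
Applied to $\{\xi\}\subset R$, this gives $|\mathsf s(R)-\xi|\le\mathsf w(R)\le d_E\diam R$.

The functions $\chi_0=\mathsf s(R(\cdot))$ and $g_0=\mathsf w(R(\cdot))$ are continuous, and they satisfy \eqref{eq:g2} and \eqref{eq:g3} with $\delta=0$. Let $v$ be causal with $v^0=1$. Solving \eqref{eq:ode} along the segment from $X$ to $X+\rho v$ defines a rigid motion of $E$, which maps $R(X)$ into $R(X+\rho v)$. With $G=\mathsf A\chi_0-B$, inequality \eqref{eq:steiner} yields
\[
|\chi_0(X+\rho v)-\chi_0(X)+\rho\,G_X(v)|\le g_0(X+\rho v)-g_0(X)+O(\rho^2).
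\]
Convolve in $X$ with a nonnegative mollifier of radius $\eta^2$, divide by $\rho$, and let $\rho\downarrow0$. The mollified quantities satisfy $|d\chi_1(v)+G_1(v)|\le dg_1(v)$ at points whose distance from $\rd\cD$ exceeds $\eta^2$.

Compose $\chi_1$ and $g_1$ with the homothety of ratio $1-\eta$ about the center of $\cD$. This gives smooth functions $\chi$ and $g_2$ on $\cD$, which converge uniformly to $\chi_0$ and $g_0$ as $\eta\to0$. Since $G$ is uniformly continuous, \eqref{eq:g1} holds with right-hand side $dg_2(v)+o(1)v^0$. For small $\eta$, we obtain $g$ by adding a small positive multiple of $t$ to $g_2$.
\end{proof}

\subsection{Comparison with free waves}
For the rest of this section, fix $N$ and a flux form $\cF$ with values in the $N\times N$ matrices. Constants may depend on these only. On a diamond $\cD$, suppose that a smooth matrix-valued 1-form $\bA$, a smooth $\Psi$ and a time function $g$ satisfy
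\begin{equation}\label{eq:H}
\begin{gathered}
\alpha^\mu(\rd_\mu+\bA_\mu)\Psi=im\beta\Psi,\qquad d\bA+\bA\wedge\bA=\cF(\Psi),\\
|\bA(v)|+|m|v^0\le dg(v)\quad\text{for causal }v,\qquad\osc_\cD g\le w_0 .
\end{gathered}
\end{equation}
Here $w_0\le1$ is a small constant, fixed in the proofs below. We do not assume that $\bA$ is skew-hermitian. The hypothesis passes to every smaller diamond.

\begin{lemma}\label{lem:comp}
Assume \eqref{eq:H}. Then $\|\Psi\|_\cD^2\le2\Flux_{\rd_-\cD}(\Psi)$. Moreover, there is a free wave $\phi$ with
\[
\|\phi\|_\cD\le\|\Psi\|_\cD,\qquad\|\Psi-\phi\|_\cD\le C(\osc_\cD g)\|\Psi\|_\cD .
\]
\end{lemma}

\begin{proof}
Let $b$ be a real 1-form with $|b(v)|\le dg(v)$ for causal $v$. Since $j(z)$ is causal for every $z\in\C^2$, we have $\pm b_\mu\alpha^\mu\le\rd_\mu g\,\alpha^\mu$ as hermitian matrices. Hence
\[
|\langle b_\mu\alpha^\mu z,z'\rangle|\le dg(j(z))^{1/2}\,dg(j(z'))^{1/2}.
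\]
The same bound holds with $m\beta$ in place of $b_\mu\alpha^\mu$. Apply this to the real and imaginary parts of the entries of $\bA$, and use \eqref{eq:coarea}. For every smooth $\Psi'$ we obtain
\[
\int_\cD|\langle\alpha^\mu\rd_\mu\Psi,\Psi'\rangle|\le C(\osc_\cD g)\|\Psi\|_\cD\|\Psi'\|_\cD .
\]
With $\Psi'=\Psi$, the first claim follows from \eqref{eq:energy} when $w_0$ is small. For the second, let $\phi$ be any free wave equal to $\Psi$ on the waist. Take $\Psi'=\Psi-\phi$, and apply \eqref{eq:energy} to $\phi$ and to $\Psi'$.
\end{proof}

Along a causal curve in $\cD$ we have $\int|\bA(\dot\gamma)|\le\osc_\cD g$. Therefore
\begin{equation}\label{eq:exp}
P_\gamma=I-\int_\gamma\bA+O\bigl((\osc_\cD g)^2\bigr)=I+O(\osc_\cD g).
\end{equation}
On a lune, the abelian form of Stokes' theorem holds up to a quadratic error.

\begin{lemma}\label{lem:stokes}
Assume \eqref{eq:H}, and put $\delta=\osc_\cD g$. For every lune $L$ of $\cD$,
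\[
\Bigl|\int_{\rd L}\bA-\int_L\cF(\Psi)\Bigr|\le C\delta\bigl(\delta+\|\Psi\|_\cD^2\bigr).
\]
\end{lemma}

\begin{proof}
Parametrize $L$ by its chords $c_\sigma(\rho)$, with $\sigma\in[0,1]$ and $\rho\in[0,2]$, the corner being at $\rho=1$. Let $P_\sigma(\rho',\rho)$ be the transport along $c_\sigma$ from $\rho$ to $\rho'$. The endpoints are fixed, and $\rd_\sigma c$ is continuous at the corner. So the first variation formula for parallel transport reads
\[
\rd_\sigma P_\sigma(2,0)=-\int_0^2P_\sigma(2,\rho)\,\cF(\Psi)(\rd_\sigma c,\rd_\rho c)\,P_\sigma(\rho,0)\,d\rho .
\]
By \eqref{eq:exp} and \eqref{eq:cone},
\[
P_{c_1}-P_{c_0}=-\int_L\cF(\Psi)+O(\delta\|\Psi\|_\cD^2).
\]
By \eqref{eq:exp} again, the left-hand side equals $-\int_{\rd L}\bA+O(\delta^2)$.
\end{proof}

\subsection{The holonomy estimate}

\begin{proposition}\label{prop:hol}
Assume \eqref{eq:H}. For any two causal curves $\gamma,\gamma'$ in $\cD$ with the same endpoints,
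\[
|P_\gamma-P_{\gamma'}|\le C\bigl((\osc_\cD g)^2+\|\Psi\|_\cD^2\bigr).
\]
\end{proposition}

\begin{proof}
If the endpoints are null separated, the two curves coincide. Otherwise, shrink $\cD$ so that the endpoints are its vertices, and put $w=\osc_\cD g$. By \eqref{eq:exp}, it suffices to show that for a fixed chord $c$ of $\cD$ and every such $\gamma$,
\begin{equation}\label{eq:goal}
\Bigl|\int_{\gamma-c}\bA\Bigr|\le C\bigl(w^2+\|\Psi\|_\cD^2\bigr).
\end{equation}
Approximating $\gamma$ by convex combinations with the straight segment, we may assume that any two of its points are timelike separated.

\emph{Step 1: bisection.} Let $I_0$ be the time interval of $\gamma$. Let $\mathcal I_k$ be its partition into $2^k$ intervals, on each of which $g\circ\gamma$ increases by $2^{-k}w$. To each $I=[a,b]\in\mathcal I_k$ we attach:
\begin{itemize}
\item the diamond $\cD_I=\cD(\gamma(a),\gamma(b))$, on which $\osc g=2^{-k}w$;
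\item the number $\nu_I=\|\Psi\|_{\cD_I}^2$;
\item the free wave $\phi_I$ given by Lemma~\ref{lem:comp} on $\cD_I$;
\item a chord $c_I$ of $\cD_I$, with $c_{I_0}=c$, and the loop $\ell_I=\gamma|_I-c_I$.
\end{itemize}

\emph{Step 2: the charge in a generation.} We claim that
\begin{equation}\label{eq:gen}
\sum_{I\in\mathcal I_k}\nu_I\le C2^{k/2}\|\Psi\|_\cD^2 .
\end{equation}
Let $I'$ run over the descendants of $I$ after $k_0$ generations. Apply \eqref{eq:chain} to each component of $\phi_I$. With Lemma~\ref{lem:comp}, this gives
\[
\sum_{I'}\nu_{I'}\le2\sum_{I'}\|\phi_I\|_{\cD_{I'}}^2+2^{k_0+1}\|\Psi-\phi_I\|_{\cD_I}^2\le C_1(1+2^{k_0}w_0^2)\,\nu_I .
\]
Fix $k_0$ with $2C_1\le2^{k_0/2}$, and require $2^{k_0}w_0^2\le1$. Iterating proves \eqref{eq:gen} when $k$ is a multiple of $k_0$. The general case follows because $\nu_{I'}\le\nu_I$ for $I'\subset I$.

\emph{Step 3: almost additivity.} For a free wave $\phi$, the form $\cF(\phi)$ is closed. Let $\Phi(\phi;\ell)$ be its flux through a loop $\ell$. By \eqref{eq:loop} and polarization,
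\begin{equation}\label{eq:Phi}
|\Phi(\phi;\ell_I)-\Phi(\phi';\ell_I)|\le C\|\phi-\phi'\|_{\cD_I}\bigl(\|\phi\|_{\cD_I}+\|\phi'\|_{\cD_I}\bigr).
\end{equation}
Define
\[
\mathcal E(I)=\int_{\ell_I}\bA-\Phi(\phi_I;\ell_I).
\]
Let $I\in\mathcal I_k$ have children $I_1$ and $I_2$. By Lemma~\ref{lem:lunes}, $\ell_I=\ell_{I_1}+\ell_{I_2}+\sum_i\rd L_i$, where the $L_i$ are at most four lunes of diamonds contained in $\cD_I$. Hence
\[
\mathcal E(I)-\mathcal E(I_1)-\mathcal E(I_2)=\sum_i\Bigl(\int_{\rd L_i}\bA-\int_{L_i}\cF(\phi_I)\Bigr)+\sum_{l=1}^2\bigl(\Phi(\phi_{I_l};\ell_{I_l})-\Phi(\phi_I;\ell_{I_l})\bigr).
\]
In the first sum, replacing $\phi_I$ by $\Psi$ costs at most $C2^{-k}w\nu_I$, by \eqref{eq:cone} and Lemma~\ref{lem:comp}. Lemma~\ref{lem:stokes} then applies to each term. In the second sum, both free waves are within $C2^{-k}w\nu_I^{1/2}$ of $\Psi$ on $\cD_{I_l}$, and we use \eqref{eq:Phi}. Altogether,
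\begin{equation}\label{eq:add}
|\mathcal E(I)-\mathcal E(I_1)-\mathcal E(I_2)|\le C2^{-k}w\,(2^{-k}w+\nu_I).
\end{equation}

\emph{Step 4: summation.} Since $g$ is a time function, the intervals in $\mathcal I_k$ have length $O(2^{-k})$. By smoothness, $\int_{\ell_I}\bA$ and $\nu_I$ are $O(4^{-k})$. By \eqref{eq:Phi} with $\phi'=0$, so is $\mathcal E(I)$. These constants depend on $\bA$, $\Psi$ and $g$, but we use them only to conclude that $\sum_{I\in\mathcal I_k}|\mathcal E(I)|\to0$.

We can now sum \eqref{eq:add} over all generations. By \eqref{eq:gen},
\[
|\mathcal E(I_0)|\le C\sum_{k\ge0}\bigl(2^{-k}w^2+2^{-k/2}w\|\Psi\|_\cD^2\bigr)\le C\bigl(w^2+w\|\Psi\|_\cD^2\bigr).
\]
Finally, $|\Phi(\phi_{I_0};\ell_{I_0})|\le C\|\Psi\|_\cD^2$ by \eqref{eq:Phi}. This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of the main a priori estimate}\label{sec:proof}

Let $(A,\psi)$ and $\cD$ be as in Proposition~\ref{prop:main}. Put $O=(-2r,0)$, and for $0<s<2r$ let $\cD_s=\cD(O,O+(s,0))$. The solution is smooth on $\cD_s$, and $\rd_-\cD_s\subset\rd_-\cD$. By conservation of charge and \eqref{eq:energy},
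\begin{equation}\label{eq:small}
\|\psi\|_{\cD_s}^2\le\Flux_{\rd_-\cD}(\psi)\le\eps_0 .
\end{equation}
In this section, constants $C$ depend only on $\fG$, its inner product and $W$.

\subsection{The bootstrap argument for the holonomy}

\begin{lemma}\label{lem:good}
Let $\eps_0$ be small enough. For each $s<2r$ there are a smooth gauge and a time function $g$ on $\cD_s$ such that
\[
|A(v)|+|m|v^0\le dg(v)\quad\text{for causal }v,\qquad\osc_{\cD_s}g\le C\eps_0 .
\]
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:gauge} with $E=\mathrm{End}(W)$, equipped with the real Hilbert--Schmidt inner product. Let $\mathsf A$ be left multiplication by $A$, and take $B=0$ and $\xi_0=I$. Then $R(X)\subset\fG$ is the set of transports from $O$ to $X$. The function
\[
w(s)=\sup_{X\in\cD_s}\diam R(X)
\]
is gauge invariant and continuous, and it tends to $0$ as $s\to0$.

Suppose that $w(s)\le w_1$, where $w_1$ is a small constant. Take $\chi$ and $g_1$ from Lemma~\ref{lem:gauge} on $\cD_s$, with $\delta=\eps_0$. By \eqref{eq:g3}, $\chi$ takes values in a fixed tubular neighborhood of $\fG$ in $E$.

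The nearest point projection $\pi$ onto $\fG$ is smooth on this neighborhood, and it commutes with left multiplication by $\fG$. Hence $\mathcal U=\pi(\chi)$ satisfies
\[
d\,\mathcal U+A\,\mathcal U=d\pi_\chi(d\chi+A\chi).
\]
By \eqref{eq:g1}, the transformed connection $A'=\mathcal U^{-1}(d\,\mathcal U+A\,\mathcal U)$ obeys $|A'(v)|\le C\,dg_1(v)$. The time function $g=Cg_1+|m|t$ has oscillation at most $C(w(s)+\eps_0)$.

If $w_1$ and $\eps_0$ are small, then \eqref{eq:H} holds for $(A',\mathcal U^{-1}\psi,g)$. Proposition~\ref{prop:hol} and \eqref{eq:small} give
\[
w(s)\le C\bigl((w(s)+\eps_0)^2+\eps_0\bigr).
\]
For $w_1$ small, this implies $w(s)\le C\eps_0$, which is less than $w_1/2$ when $\eps_0$ is small. By continuity, $w(s)\le C\eps_0$ for all $s<2r$. The gauge just constructed has the required properties.
\end{proof}

\subsection{The linearized equations}
Fix $s<2r$, and work on $\cD_s$ in the gauge of Lemma~\ref{lem:good}. Write $\cF_0(\psi)=\kappa^{-1}\star J$. The linearization of \eqref{CSD} at $(A,\psi)$ is
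\begin{equation}\label{eq:lin}
\alpha^\mu(\bD_\mu\zeta+b_\mu\psi)=im\beta\zeta,\qquad
db+A\wedge b+b\wedge A=\cF_0(\zeta,\psi)+\cF_0(\psi,\zeta).
\end{equation}
Fix $\nu\in\{0,1,2\}$. By translation invariance, $(b,\zeta)=(\rd_\nu A,\rd_\nu\psi)$ is a solution. By gauge invariance, so is $(-\bD\chi,\chi\psi)$ for every smooth $\fg$-valued $\chi$, where $\bD\chi=d\chi+[A,\chi]$. Add these two solutions, with $A_\nu+\chi$ in place of $\chi$. We find that
\begin{equation}\label{eq:bz}
b=F_{\nu\mu}dx^\mu-\bD\chi,\qquad\zeta=\bD_\nu\psi+\chi\psi
\end{equation}
solve \eqref{eq:lin}.

To choose $\chi$, apply Lemma~\ref{lem:gauge} with
\[
E=\fg,\qquad\mathsf A=[A,\cdot\,],\qquad B=F_{\nu\mu}dx^\mu,\qquad\xi_0=0,\qquad\delta=\tfrac18 .
\]
Let $M$ be the largest diameter of the reachable sets over $\cD_s$. We obtain $\chi$ and a time function $g'$ such that
\begin{equation}\label{eq:b}
|b(v)|\le C\,dg'(v),\qquad\osc_{\cD_s}g'\le C\max\{M,1\},\qquad|\chi(O)|\le\tfrac18 .
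\end{equation}

On $\rd_-\cD_s$ the reachable set is a single point, obtained by integrating along a null segment. So \eqref{eq:g3} gives $|\chi|\le1+Cr\sup_{\rd_-\cD}|F|$ there. The quantities $|F|$, $|\psi|$ and $|\bD\psi|$ are gauge invariant, and they are bounded on the compact set $\rd_-\cD$. Therefore
\begin{equation}\label{eq:K}
\Flux_{\rd_-\cD_s}(\zeta)\le K,
\end{equation}
where $K$ depends on the solution but \emph{not on $s$}.

\subsection{Conclusion of the proof}
Let $\eta\in(0,1)$ be a small constant, to be fixed below. Put
\[
\lambda=\frac{\eta}{\max\{M,1\}},\qquad
\bA=\begin{pmatrix}A&0\\ \lambda b&A\end{pmatrix},\qquad
\Psi=\begin{pmatrix}\psi\\ \lambda\zeta\end{pmatrix}.
\]
By \eqref{CSD} and \eqref{eq:lin}, this pair satisfies the two equations in \eqref{eq:H}. The flux form is
\[
\cF\begin{pmatrix}\psi_1\\ \psi_2\end{pmatrix}=\begin{pmatrix}\cF_0(\psi_1)&0\\ \cF_0(\psi_2,\psi_1)+\cF_0(\psi_1,\psi_2)&\cF_0(\psi_1)\end{pmatrix},
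\]
which does not depend on $\lambda$. By Lemma~\ref{lem:good} and \eqref{eq:b}, the pointwise bound in \eqref{eq:H} holds with the time function $g+C\lambda g'$. Its oscillation is at most $C(\eps_0+\eta)$.

So \eqref{eq:H} holds when $\eta$ and $\eps_0$ are small. By Lemma~\ref{lem:comp}, \eqref{eq:small} and \eqref{eq:K},
\begin{equation}\label{eq:Psi}
\lambda^2\|\zeta\|_{\cD_s}^2\le\|\Psi\|_{\cD_s}^2\le2\eps_0+2\lambda^2K .
\end{equation}
It remains to bound $M$ independently of $s$. We may assume that $M\ge1$, so that $\lambda M=\eta$.

Let $\gamma$ be a causal curve from $O$ to $X\in\cD_s$, and let $P_\gamma$ be the transport of $A$ along it. The transport of $\bA$ is
\[
\mathbf P_\gamma=\begin{pmatrix}P_\gamma&0\\-\lambda y_\gamma P_\gamma&P_\gamma\end{pmatrix},
\]
where $y_\gamma$ is the final value of the solution of $\dot y+[A(\dot\gamma),y]=b(\dot\gamma)$ with initial value $0$. By \eqref{eq:bz},
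\[
y_\gamma=\xi_\gamma-\chi(X)+P_\gamma\chi(O)P_\gamma^{-1}.
\]
The matrix $P_\gamma$ is unitary, and $|\mathbf P_\gamma|\le C$. So for two curves with the same endpoint, \eqref{eq:b} gives
\[
\lambda|\xi_\gamma-\xi_{\gamma'}|\le C|\mathbf P_\gamma-\mathbf P_{\gamma'}|+\tfrac14\lambda .
\]
Take the supremum over $X$, $\gamma$ and $\gamma'$. By Proposition~\ref{prop:hol} and \eqref{eq:Psi},
\[
\eta=\lambda M\le C\bigl((\eps_0+\eta)^2+\eps_0+\lambda^2K\bigr)+\tfrac14\eta .
\]
Fix first $\eta$ and then $\eps_0$ so small that $C((\eps_0+\eta)^2+\eps_0)\le\eta/4$. These choices do not involve $K$. It follows that $\eta\le2C\lambda^2K$, that is, $M^2\le2C\eta K$.

Thus $\lambda$ is bounded below independently of $s$. By \eqref{eq:Psi}, $\|\zeta\|_{\cD_s}$ is bounded independently of $s$. Since $\chi$ acts skew-hermitianly,
\[
\rd_\nu|\psi|^2=2\,\mathrm{Re}\langle\bD_\nu\psi,\psi\rangle=2\,\mathrm{Re}\langle\zeta,\psi\rangle,
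\]
and hence $|\rd_\nu|\psi||\le|\zeta|$. So the $L^2$ norm of $\rd_\nu|\psi|$ on $B_t\cap\cD_s$ is bounded uniformly in $t$ and $s$. Letting $s\uparrow2r$ proves \eqref{eq:main}. This completes the proof of Proposition~\ref{prop:main}. \qed

\appendix
\section{The temporal gauge and the conformal inversion}\label{app}

\subsection{Reduced system in the temporal gauge}\label{app:temporal}
When $A_0=0$, the system \eqref{CSD} consists of the constraint $F_{12}=\kappa^{-1}J^0$ and the evolution equations
\begin{equation}\label{eq:temp}
\alpha^\mu\rd_\mu\psi=-(\alpha^1A_1+\alpha^2A_2)\psi+im\beta\psi,\qquad\kappa\,\rd_tA_1=J^2,\qquad\kappa\,\rd_tA_2=-J^1 .
\end{equation}
The Dirac equation implies $\bD_\mu J^\mu=0$. Hence
\[
\kappa\,\rd_tF_{12}=-\bD_1J^1-\bD_2J^2=\rd_tJ^0,
\]
and the constraint is propagated.

The system \eqref{eq:temp} is semilinear and symmetric hyperbolic, with speeds at most $1$. By Picard iteration in the algebra $H^2(\R^2)$, smooth compactly supported data have a smooth solution for a time that depends only on their $H^2$ norm. Smooth solutions are unique in backward cones.

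Call a set a \emph{domain} if it is relatively open in $\{t\ge0\}$, contains $\{t=0\}$, and contains $\cC^-(X)\cap\{t\ge0\}$ whenever it contains $X$. By localizing the data and using uniqueness, we see that there is a largest domain $\cO$ on which a smooth solution of \eqref{eq:temp} exists. Any smooth solution of \eqref{CSD} on a domain can be put in the temporal gauge, by solving an ODE in $t$ starting from $t=0$. This gives uniqueness up to gauge.

\begin{lemma}\label{lem:cont}
Let $X=(t_*,x_*)$. Suppose that $(\cC^-(X)\cap\{t\ge0\})\setminus\{X\}$ is contained in $\cO$, and that all covariant derivatives of $\psi$ are bounded on this set. Then $X\in\cO$.
\end{lemma}

\begin{proof}
If the ordinary derivatives of $\psi$ of order at most $k$ are bounded on the cone, then by \eqref{eq:temp} so are those of $A$. Expanding $\bD^{(k+1)}\psi$ then bounds $\rd^{(k+1)}\psi$. By induction, all derivatives of $(A,\psi)$ are bounded on the cone.

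At time $t_*-\rho$, the solution is smooth near the closed disc $|x-x_*|\le\rho$. So on some disc of radius $\rho'\in(\rho,2\rho)$, its $C^3$ norm is bounded independently of $\rho$. Extend these data to compactly supported data on $\R^2$ with uniformly bounded $H^2$ norm. For small $\rho$, the resulting solution of \eqref{eq:temp} exists for a time longer than $\rho'$. The open cone over the larger disc contains $X$, and it can be added to $\cO$.
\end{proof}

\subsection{Conformal inversion}
The map $X\mapsto\tilde X=-X^{-1}$ is given by $(\tilde t,\tilde x)=(-t,x)/\tau^2$, where $\tau^2=\det X$. It takes $\{|x|<t\}$ onto $\{|\tilde x|<-\tilde t\}$.

\begin{lemma}\label{lem:inv}
Let $m=0$. Let $A$ be the pullback of $\tilde A$, and let $\psi(X)=\tau^{-1}X^{-1}\tilde\psi(\tilde X)$. Then $(A,\psi)$ solves \eqref{CSD} if and only if $(\tilde A,\tilde\psi)$ does. Moreover, $\star j(\psi)$ is the pullback of $\star j(\tilde\psi)$.
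\end{lemma}

\begin{proof}
Let $\varepsilon=\alpha^1\alpha^2$. A direct computation shows that
\[
\Sigma:=\star\alpha=\tfrac12\,dX\,\varepsilon\wedge dX .
\]
We have $d\tilde X=X^{-1}dX\,X^{-1}$ and $X^{-1}\varepsilon X^{-1}=\tau^{-2}\varepsilon$. So the pullback of $\tilde\Sigma$ is $S\Sigma S$, where $S=\tau^{-1}X^{-1}$ is real and symmetric. Hence $\star j$ and $\star J$ transform by pullback, as $F$ does.

The Dirac equation can be written as $\Sigma\wedge\bD\psi=0$. Now
\[
S=-(\rd_t-\alpha^1\rd_1-\alpha^2\rd_2)\tau^{-1},
\]
and $\tau^{-1}$ solves the wave equation in $\{|x|<t\}$. So $\Sigma\wedge dS=0$. Therefore $S\,\Sigma\wedge\bD\psi$ is the pullback of $\tilde\Sigma\wedge\tilde\bD\tilde\psi$.
\end{proof}

\end{document}
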